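\documentclass[10pt]{article}
\usepackage{fullpage,amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,linkcolor=blue]{hyperref}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{thmx}{Theorem}
\renewcommand{\thethmx}{\Alph{thmx}}
\theoremstyle{definition}
\newtheorem{de}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\e}{\mathrm{e}}
\newcommand{\eps}{\varepsilon}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cJ}{\mathcal{J}}

\begin{document}
\title{Exceptional moduli for the sum-of-digits function\\ in arithmetic progressions}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $s_q(n)$ be the base-$q$ digit sum of $n$ and let $(b,q-1)=1$. By theorems of Spiegelhofer and Toumi, $s_q \bmod b$ has level of distribution $1$. We determine how many moduli are exceptional. For $D\le x^{1-\eps}$, all but $Dx^{-1/2+\eps}$ of the moduli up to $D$ give equidistribution in every residue class, with a power saving, and the exponent $1/2$ is best possible. Moduli composed of a fixed finite set of primes are never exceptional for large $x$, so that they have level $1$ individually. We also prove that $s_q(p)\bmod b$ is equidistributed, with a power saving, over the primes of every arithmetic progression in $[1,x]$ with at least $x^{2/3+\eps}$ terms. These results come from an inverse theorem which holds for all automatic sequences orthogonal to the periodic ones.
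\end{abstract}

\tableofcontents

\section{Introduction}

Fix a base $q\ge2$ and write $s_q(n)$ for the sum of the digits of an integer $n\ge0$ in this base. Let $b\ge2$ be coprime to $q-1$. We are concerned with the counting function
\[
A_{y,z}(a,b;r,m)=\big|\{y\le n<z\,:\, s_q(n)\equiv a \bmod b,\ n\equiv r \bmod m\}\big|.
\]
For a fixed modulus $m$, its behaviour was found by Gelfond~\cite{Gel}.

\begin{thmx}[Gelfond, 1968]\label{thmGel}
There is $\lambda=\lambda(b,q)<1$ such that $A_{0,x}(a,b;r,m)=x/(bm)+O(x^\lambda)$.
\end{thmx}

Arithmetic applications require $m$ to grow with $x$, and the natural question is which moduli $m\le x^{1-\eps}$ still give equidistribution. We measure this by
\[
E(x;m)=\max_{a,r}\ \sup_{\substack{0\le y<z\\ z-y\le x}}\Big|A_{y,z}(a,b;r,m)-\frac{z-y}{bm}\Big|,
\]
for which the trivial bound is $x/m+1$. In the Thue--Morse case $q=b=2$, Gelfond's exponent $\log3/\log4$ gives a nontrivial bound for $m\le x^{0.207}$.

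\subsection{Earlier results on large moduli}

Larger moduli have been studied on average. Fouvry and Mauduit~\cite{FM1,FM2} obtained the level of distribution $0.5924$ for the Thue--Morse sequence, and a level tending to $1$ as $q\to\infty$. M\"ullner and Spiegelhofer~\cite{MS} raised the first value to $2/3$. Spiegelhofer~\cite{Spi} then reached level $1$ by a reduction to the Gowers norms studied by Konieczny~\cite{Kon}. Toumi~\cite{Tou} extended this to all $q$ and $b$, with an explicit exponent.

\begin{thmx}[Spiegelhofer, 2020; Toumi, 2025]\label{thmST}
For every $\eps>0$ there is $\eta>0$ such that
\[
\sum_{m\le x^{1-\eps}}E(x;m)\ll x^{1-\eta}.
\]
\end{thmx}

Thus the moduli which fail have density at most a very small negative power of $x$. Theorem~\ref{thmST} does not say what these moduli are, or how many there really are. It gives no information on a given large modulus such as $3^k$, or on a thin family such as the squares.

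For primes, Gelfond's problem was solved by Mauduit and Rivat~\cite{MR}. A linear phase was added by Martin, Mauduit and Rivat~\cite{MMR}, and M\"ullner~\cite{Mul} treated automatic sequences.

\begin{thmx}[Mauduit/Rivat, 2010; Martin/Mauduit/Rivat, 2014]\label{thmMR}
There is $\sigma=\sigma(b,q)>0$ such that, for $0<\ell<b$ and $\xi\in\R$,
\[
\sum_{n\le x}\Lambda(n)\,\e\Big(\frac{\ell}{b}s_q(n)+n\xi\Big)\ll x^{1-\sigma}.
\]
\end{thmx}

This reaches the progressions in $[1,x]$ with more than $x^{1-\sigma+\eps}$ terms, where the known values of $\sigma$ are small.

\subsection{Notation}

\begin{itemize}
\item $\e(t)=e^{2\pi it}$, $\T=\R/\Z$, $\{t\}$ is the fractional part of $t$, and $\|t\|$ is the distance from $t$ to $\Z$. Arcs of $\T$ are half-open. The symbol $\E$ denotes an average over a finite set.
\item A sequence $f:\Z_{\ge0}\to\mathbb C$ is \emph{admissible} if it is $q$-automatic (see~\cite{AS}), if $|f|\le1$, and if $\sum_{n<N}f(r+nm)=o(N)$ for all fixed $r\ge0$ and $m\ge1$. By Theorem~\ref{thmGel}, the sequences
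\[
t_\ell(n)=\e(\ell s_q(n)/b)\qquad(0<\ell<b)
\]
are admissible. The Rudin--Shapiro sequence is another example.
\item For integers $N,m\ge1$ we put
\[
S_f(N;m)=\max_{r\ge0}\ \max_{N'\le N}\Big|\sum_{0\le n<N'}f(r+nm)\Big|.
\]
By orthogonality of the characters modulo $b$,
\begin{equation}\label{link}
E(x;m)\le 1+\max_{0<\ell<b}S_{t_\ell}(N;m)\qquad\text{whenever } N\ge x/m.
\end{equation}
\item Implied constants and the meaning of ``large'' may depend on $q$, $b$, the sequences, and the fixed parameters such as $\eps,\kappa,K$. They never depend on the progression.
\end{itemize}

\subsection{Main results}

Our main theorem gives the number of exceptional moduli, up to a factor $x^\eps$, in the whole range of Theorem~\ref{thmST}.

\begin{thm}\label{main}
Let $b,q\ge2$ with $(b,q-1)=1$, and let $0<\eps<1$. There is $\eta>0$ such that, for all large $x$ and all $1\le D\le x^{1-\eps}$,
\[
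\Big\lfloor\frac{D}{2q\sqrt x}\Big\rfloor\ \le\ \Big|\Big\{m\le D\,:\,E(x;m)>\frac{x^{1-\eta}}{m}\Big\}\Big|\ \le\ \frac{D}{\sqrt x}\,x^{\eps}.
\]
\end{thm}

The lower bound comes from the multiples of a single modulus of size about $\sqrt x$. The upper bound says that all the other exceptions together are hardly more numerous. For $D>x^{1/2+\eps}$ it would not follow from any improvement of the exponent in Theorem~\ref{thmST}. Indeed, $E(x;m)\gg1$ for every $m$, so a first moment cannot give a bound smaller than about $D^2/x$.

It follows that level $1$ persists on every set of moduli of square-root size.

\begin{cor}\label{sparse}
Under the same hypotheses there is $\eta>0$ such that, for $1\le D\le x^{1-\eps}$ and every set $\mathcal M$ of integers in $[1,D]$,
\[
\sum_{m\in\mathcal M}m\,E(x;m)\ll x^{1-\eta}\big(|\mathcal M|+\sqrt D\big).
\]
\end{cor}

Dyadic intervals $\mathcal M$ give back Theorem~\ref{thmST}, and the set of squares is also allowed. The next theorem reaches level $1$ with no averaging at all.

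\begin{thm}\label{single}
Let $b,q,\eps$ be as above. There is $\eta>0$ with the following property. Let $\mathcal S$ be a finite set of primes, and let $m^*$ be the largest divisor of $m$ with no prime factor in $\mathcal S$. Then
\[
E(x;m)\ll_{\mathcal S}\frac{x^{1-\eta}}{m}\qquad\text{for every $m$ with } mm^*\le x^{1-\eps}.
\]
\end{thm}

For instance, the Thue--Morse sequence up to $x$ is equidistributed in every class modulo every power $3^k\le x^{1-\eps}$. The implied constant is ineffective. For primes we prove the following.

\begin{thm}\label{primes}
Let $b,q,\eps$ be as above. There is $\eta>0$ such that, for every $a$ and every arithmetic progression $\cP\subset[1,x]$ with $|\cP|\ge x^{2/3+\eps}$,
\[
\big|\{p\in\cP \text{ prime}\,:\,s_q(p)\equiv a\bmod b\}\big|=\frac1b\,\big|\{p\in\cP\text{ prime}\}\big|+O\big(|\cP|x^{-\eta}\big).
\]
\end{thm}

This covers every modulus up to $x^{1/3-\eps}$ and every interval of length $x^{2/3+\eps}$, in every base.

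The upper bounds above are proved for sums of an arbitrary admissible sequence. They rest on the fact that an exceptional modulus has a very special expansion.

\begin{de}
Let $H\ge1$ and $0<\delta\le1/2$. A positive integer $m$ is \emph{$(H,\delta)$-split} if there are integers $h,z,j,v$ such that
\[
hm=zq^j+v,\qquad 1\le h\le H,\qquad z\ge1,\qquad j\ge0,\qquad 0<|v|\le\delta q^j.
\]
\end{de}

In other words, a small multiple of $m$ has a long run of digits $0$, or of digits $q-1$. The definition implies
\begin{equation}\label{splitsize}
1/\delta\le q^j\le zq^j\le 2hm,\qquad\text{and hence}\qquad m\ge 1/(2H\delta).
\end{equation}

\begin{thm}\label{general}
Let $f$ be admissible, let $0<\eps<1$ and let $K\ge1$ be an integer. There is $\eta\in(0,1)$ such that, for large $N$ and $1\le D\le N^K$, the set
\[
\mathcal E=\{m\le D\,:\,S_f(N;m)\ge N^{1-\eta}\}
\]
has the following properties.
\begin{enumerate}
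\item[(i)] Every element of $\mathcal E$ is $(N^\eps,N^{\eps-1})$-split.
\item[(ii)] $|\mathcal E|\le N^\eps(D/N)^{1/2}$.
\end{enumerate}
\end{thm}

Everything is deduced from the following inverse theorem. Products of this shape, with small multipliers $m_i$, were studied by Dartyge and Tenenbaum~\cite{DT}.

\begin{thm}\label{inverse}
Let $f_1,\dots,f_\nu$ be $q$-automatic sequences bounded by $1$, with $f_1$ admissible. Let $0<\kappa<1$ and let $K\ge1$ be an integer. There is $\eta\in(0,1)$ such that the following holds for large $N$. Suppose that
\[
\Big|\sum_{n\in I}\ \prod_{i=1}^{\nu}f_i(r_i+nm_i)\Big|\ge N^{1-\eta}
\]
for an interval $I\subset[0,N)$ and integers $r_i\ge0$ and $1\le m_i\le N^K$. Then for \emph{every} integer $j\ge0$ there are integers
\[
1\le i\le\nu,\qquad 0\le j'\le(2K+2)\log_qN,\qquad 1\le h\le N^\kappa,\qquad |h'|\le N^\kappa
\]
such that
\begin{equation}\label{relation}
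\Big\|\frac{hm_1}{q^j}+\frac{h'm_i}{q^{j'}}\Big\|\le N^{\kappa-1},\qquad\text{and}\qquad \frac{h}{q^j}+\frac{h'}{q^{j'}}\ne0\ \text{ if } i=1.
\end{equation}
\end{thm}

To interpret this, take $\nu=1$. Knowing $m/q^j$ modulo $1$ to precision $1/N$ amounts to knowing a window of $\log_qN$ digits of $m$. The theorem says that, up to small rational factors, each window of an exceptional modulus either vanishes or occurs a second time. This doubling is the origin of the exponent $1/2$.

The idea of removing blocks of digits by differencing until a Gowers norm remains is due to Spiegelhofer~\cite{Spi,Cubes}, who built on~\cite{MR,MS}; Toumi~\cite{Tou} follows the same plan. In~\cite{Spi,Tou} the shifts are controlled on average over $m$. Here the modulus is fixed and the surviving block can be anywhere. Each of the other blocks is removed by a set of shifts chosen for that block alone. For this reason only relations between \emph{two} windows can obstruct the argument.

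\begin{rem}
In Theorem~\ref{inverse} one may take
\[
\eta=\frac{\kappa\,c_d}{6d\,2^d},\qquad d=\nu\Big(\Big\lceil\frac{6(K+1)}{\kappa}\Big\rceil+1\Big),
\]
where $c_d$ is the exponent of $f_1$ in Lemma~\ref{BKM}. Our savings are therefore effective but very small. We do not settle Spiegelhofer's question~\cite{Spi} whether the moduli in Theorem~\ref{thmST} can be taken up to $x(\log x)^{-B}$.
\end{rem}

Sections~\ref{sec:tools} and~\ref{sec:digits} contain the auxiliary results. Theorem~\ref{inverse} is proved in Section~\ref{sec:inverse} and Theorem~\ref{general} in Section~\ref{sec:general}. The last three sections derive Theorems~\ref{primes}, \ref{single} and~\ref{main}.

\section{Tools}\label{sec:tools}

\subsection{Gowers norms}

Let $\mathcal C$ denote complex conjugation. For a function $F$ on an abelian group and $\mathbf y=(y_1,\dots,y_d)$, put
\[
\Delta_{\mathbf y}F(t)=\prod_{\omega\in\{0,1\}^d}\mathcal C^{\omega_1+\dots+\omega_d}F(t+\omega\cdot\mathbf y),\qquad
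\|F\|_{U^d}^{2^d}=\iint\Delta_{\mathbf y}F(t)\,dt\,d\mathbf y.
\]
We use counting measure on $\Z$, and probability measure on $\T$ and $\Z/Q\Z$. For $d\ge2$ this defines a norm, which is invariant under translations and under multiplication by characters. The Gowers--Cauchy--Schwarz inequality bounds the corresponding integral of $2^d$ different functions by the product of their norms. These facts and the next lemma can be found in~\cite[Appendix B]{GT1}. The argument behind the lemma goes back to Babai, Nisan and Szegedy~\cite{BNS}.

\begin{lemma}[Box inequality]\label{box}
Let $F,F_1,\dots,F_k$ be complex functions on a product $\cB_1\times\dots\times\cB_k$ of nonempty finite sets. Suppose that each $F_s$ is bounded by $1$ and does not depend on the $s$-th variable. Then
\[
\Big|\E_{\mathbf u}F(\mathbf u)\prod_{s=1}^kF_s(\mathbf u)\Big|^{2^k}\le
\E_{\mathbf u^{(0)},\mathbf u^{(1)}}\prod_{\omega\in\{0,1\}^k}\mathcal C^{\omega_1+\dots+\omega_k}F\big(u_1^{(\omega_1)},\dots,u_k^{(\omega_k)}\big).
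\]
In particular, the right-hand side is nonnegative.
\end{lemma}

Our source of cancellation is the theorem of Byszewski, Konieczny and M\"ullner~\cite[Theorem A]{BKM}, which reads as follows in our normalization. For digit sums, see also~\cite{Kon,Tou}.

\begin{lemma}\label{BKM}
Let $f$ be admissible and $d\ge2$. There is $c_d\in(0,1]$ such that $\|f\mathbf 1_{[0,X)}\|_{U^d(\Z)}^{2^d}\ll X^{d+1-c_d}$ for all integers $X\ge0$.
\end{lemma}

For an integer $Q\ge1$, a \emph{$Q$-step function} is a function on $\T$ which is bounded by $1$ and constant on each arc $[v/Q,(v+1)/Q)$ with $v\in\Z$.

\begin{lemma}\label{transfer}
Let $F:\Z\to\mathbb C$ be supported in $[0,Q)$ and let $G(t)=F(\lfloor Q\{t\}\rfloor)$. For $d\ge2$,
\[
\|G\|_{U^d(\T)}^{2^d}\ll_d Q^{-d-1}\|F\|_{U^d(\Z)}^{2^d}.
\]
\end{lemma}

\begin{proof}
Let $\tilde F$ be the $Q$-periodic extension of $F$. In the integral defining the norm of $G$, fix the fractional parts of $Qt,Qy_1,\dots,Qy_d$. What remains is a Gowers inner product of translates of $\tilde F$ on $\Z/Q\Z$. Hence $\|G\|_{U^d(\T)}\le\|\tilde F\|_{U^d(\Z/Q\Z)}$.

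Every cube in $\Z/Q\Z$ has a unique lift to $\Z$ in which the base vertex and its $d$ neighbours lie in $[0,Q)$. The other vertices then lie in $[-dQ,dQ)$, where $\tilde F$ is a sum of $2d$ translates of $F$. The Gowers--Cauchy--Schwarz inequality on $\Z$ gives
\[
Q^{d+1}\|\tilde F\|_{U^d(\Z/Q\Z)}^{2^d}\le(2d)^{2^d}\|F\|_{U^d(\Z)}^{2^d}.\qedhere
\]
\end{proof}

\subsection{Distribution modulo one}

Let $D_N(\theta)$ be the discrepancy of $(n\theta)_{0\le n<N}$ with respect to the arcs of $\T$. The Erd\H os--Tur\'an inequality gives, for every integer $M\ge1$,
\begin{equation}\label{ET}
D_N(\theta)\ll\frac1M+\sum_{h=1}^{M}\frac1{hN\|h\theta\|}.
\end{equation}
We also use a lemma of Vinogradov, in the form given in~\cite[Lemma 3.2]{GT2}.

\begin{lemma}\label{vino}
Let $0<\sigma<1/2$ and $0<\delta\le\sigma/2$. Suppose that $n\gamma$ lies modulo $1$ in a fixed interval of length $\delta$ for at least $\sigma X$ integers $n\in[1,X]$. Then there is an integer $g$ with $1\le g\ll\sigma^{-O(1)}$ and $\|g\gamma\|\ll\delta\sigma^{-O(1)}/X$. All constants are absolute.
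\end{lemma}

The next lemma supplies shifts which nearly fix one rotation and remain well spread for another.

\begin{lemma}\label{shifts}
Let $\theta,\theta'\in\R$ and let $U,P\ge1$ be integers. There is a nonempty set $\cB$ of integers such that $|u|\le U$ and $\|u\theta'\|\le1/P$ for all $u\in\cB$, and such that every arc $\mathcal A$ of length $1/P$ satisfies
\[
\frac{|\{u\in\cB\,:\,u\theta\in\mathcal A\}|}{|\cB|}\ll\frac1P\bigg(1+\sum_{0<|h|<P}\ \sum_{|h'|<P}\min\Big(1,\frac1{U\|h\theta+h'\theta'\|}\Big)\bigg).
\]
\end{lemma}

\begin{proof}
Choose an arc $\mathcal A'$ of length $1/P$ which contains $u\theta'$ for as many $u\in\{1,\dots,U\}$ as possible, and let $\cB_0$ be the set of these $u$. Then $|\cB_0|\ge U/P$. We take $\cB=\cB_0-u_0$ for some $u_0\in\cB_0$. Since $\mathcal A$ is arbitrary, it suffices to prove the inequality for $\cB_0$.

Consider the Fej\'er kernel
\[
\phi(t)=\Big(\frac{\sin\pi Pt}{P\sin\pi t}\Big)^2=\frac1P\sum_{|h|<P}\Big(1-\frac{|h|}P\Big)\e(ht).
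\]
We have $\phi(t)\gg1$ for $\|t\|\le1/(2P)$, and $0\le\phi(t)\le\min(1,(P\|t\|)^{-2})$ for all $t$. If $t,t'$ are the centres of $\mathcal A,\mathcal A'$, the number to be bounded is
\[
\ll\sum_{u=1}^U\phi(u\theta-t)\,\phi(u\theta'-t').
\]
Expand the first factor. The term $h=0$ is $P^{-1}\sum_u\phi(u\theta'-t')\ll|\cB_0|/P$, because no arc of length $1/P$ receives more than $|\cB_0|$ of the points $u\theta'$. For $h\ne0$ we expand the second factor as well. The pair $(h,h')$ contributes at most $P^{-2}\min(U,\|h\theta+h'\theta'\|^{-1})$, and $U/P^2\le|\cB_0|/P$.
\end{proof}

\subsection{Ridout's theorem}

\begin{lemma}\label{ridout}
Let $\mathcal S$ be a finite set of primes and let $\sigma>0$. With the notation of Theorem~\ref{single}, all distinct positive integers $X,Y$ satisfy
\[
|X/Y-1|\;X^*\,Y^*\gg_{\mathcal S,\sigma}\max(X,Y)^{-\sigma}.
\]
\end{lemma}

This is a form of Ridout's theorem~\cite{Rid}. It is also the two-dimensional case of the $p$-adic Subspace Theorem~\cite[Chapter 7]{BG}, with the forms $X-Y,\,X$ at infinity and $X,\,Y$ at the primes of $\mathcal S$. The finitely many exceptional ratios $X/Y\ne1$ are absorbed in the constant.

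\section{Lemmas on blocks of digits}\label{sec:digits}

We first cut an automatic sequence into functions of single blocks.

\begin{lemma}[Cutting into blocks]\label{blocks}
Let $f$ be $q$-automatic with $|f|\le1$. Let $L\ge1$, $1\le j_0\le w$ and $z\ge0$ be integers. Put $Q=q^w$ and $\cJ=\{j_0,j_0+w,\dots,j_0+Lw\}$, and let $j\in\cJ$ with $j\ne j_0$. On the integers $n$ with $\lfloor n/q^{j_0+Lw}\rfloor=z$, the function $f(n)$ is a sum of $O_{f,L}(1)$ products
\[
\prod_{j'\in\cJ}G_{j'}\big(n/q^{j'}\big),
\]
where the $G_{j'}$ are $Q$-step functions. If $f$ is admissible, then in each product $\|G_j\|_{U^d(\T)}^{2^d}\ll_{f,d}Q^{-c_d}$ for all $d\ge2$.
\end{lemma}

\begin{proof}
Take an automaton which computes $f$ and allows leading zeros. Call two words \emph{equivalent} if they induce the same map on its states. There are finitely many classes, and we fix a representative of each. Replacing a factor of the expansion of $n$ by an equivalent word does not change the value of $f$.

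For $j'\in\cJ$, block $j'$ consists of the digits of $n$ in the positions $[\max(0,j'-w),j')$. It is determined by $\lfloor Q\{n/q^{j'}\}\rfloor$. We split according to the classes of all the blocks other than block $j$, which gives $O_{f,L}(1)$ cases. In each case, for $j'\ne j$, we let $G_{j'}$ be a $Q$-step function which detects the prescribed class.

The classes of the words above and below block $j$ are now fixed, and we replace these two words by their representatives. If block $j$ represents the integer $v=\lfloor Q\{n/q^j\}\rfloor$, we obtain
\[
f(n)=F(v),\qquad F(v)=f(X+q^lv)\mathbf 1_{[0,Q)}(v),\qquad X=u_0+q^lQu_1,
\]
where $l,u_0,u_1$ are nonnegative integers bounded in terms of $f$. We set $G_j(t)=F(\lfloor Q\{t\}\rfloor)$.

The $U^d(\Z)$ norm of $F$ equals that of
\[
f(n)\big(\mathbf 1_{[0,X+q^lQ)}(n)-\mathbf 1_{[0,X)}(n)\big)\,\mathbf 1_{n\equiv X\bmod q^l}.
\]
The last factor is an average of characters, with coefficients of modulus $1$. The triangle inequality and Lemma~\ref{BKM} therefore give $\|F\|_{U^d(\Z)}^{2^d}\ll Q^{d+1-c_d}$. We conclude by Lemma~\ref{transfer}.
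\end{proof}

The following carry lemma needs no hypothesis on $\theta$, which is essential because most windows of $m$ will be out of our control. The proof is Hecke's telescoping argument for intervals of bounded remainder~\cite{Hec}.

\begin{lemma}[Carry lemma]\label{carry}
Let $G$ be a $Q$-step function, let $\theta,\beta\in\R$ and $u\in\Z$, and let $I$ be an interval containing at most $N$ integers. Then
\[
\big|\{n\in I\,:\,G((n+u)\theta+\beta)\ne G(n\theta+\beta)\}\big|\le NQ\|u\theta\|+|u|.
\]
\end{lemma}

\begin{proof}
Write $u\theta\equiv\delta\bmod1$ with $|\delta|=\|u\theta\|$. Put $x_n=Q(n\theta+\beta)$ and $k_n=\lfloor x_n+Q\delta\rfloor-\lfloor x_n\rfloor$. The two values of $G$ agree when $k_n=0$. The integers $k_n$ are all nonnegative or all nonpositive, so the number of nonzero ones is at most $|\sum_{n\in I}k_n|$. Since $x_{n+u}\equiv x_n+Q\delta\bmod1$, we have
\[
k_n=Q\delta+\{x_n\}-\{x_{n+u}\}.
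\]
On summing over $I$, all but at most $|u|$ fractional parts of each sign cancel.
\end{proof}

The last two lemmas concern the relations~\eqref{relation}.

\begin{lemma}\label{binomial}
Let $h,h',k$ be integers with $1\le h\le H$ and $|h'|\le H$. Suppose that $u=h+h'q^k\ne0$.
\begin{enumerate}
\item[(1)] We have $|u|\ge1/(2H)$.
\item[(2)] If $k\ge0$, then $(u,q^s)\le2H^q$ for all $s\ge0$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) If $q^k\le1/(2H)$, then $|u|\ge1/2$. Otherwise $u$ is a nonzero multiple of $\min(1,q^k)\ge1/(2H)$.

(2) If $2^k>H$, every prime factor of $q$ divides $u$ and $h$ to the same power, so $(u,q^s)\le h$. Otherwise $|u|\le2H^{1+\log_2q}\le2H^q$.
\end{proof}

\begin{lemma}[The leading window]\label{top}
Let $m\ge1$, $j,j'\ge0$, $1\le h\le H$ and $|h'|\le H$ be integers. Put $\theta=m/q^j$ and $\gamma=hm/q^j+h'm/q^{j'}$. If
\[
\gamma\ne0,\qquad\theta\le1/(4H),\qquad\|\gamma\|<\theta/(2H),
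\]
then $m$ is $(H,2H\theta)$-split.
\end{lemma}

\begin{proof}
By Lemma~\ref{binomial}(1), $|\gamma|\ge\theta/(2H)$. So the integer $z$ nearest to $\gamma$ is not zero. The number $|h'm/q^{j'}-z|$ differs from $h\theta$ by less than $\theta/2$, whence
\[
0<|h'm-zq^{j'}|\le2H\theta\,q^{j'}\le q^{j'}/2.
\]
It follows that $h'$ is nonzero and has the sign of $z$. We change both signs if necessary.
\end{proof}

\section{Proof of Theorem~\ref{inverse}}\label{sec:inverse}

Suppose that for some $j\ge0$ no relation~\eqref{relation} holds. We shall bound the sum. Put $\theta=m_1/q^j$. The case $i=1$, $h'=0$ of our assumption says that
\begin{equation}\label{minor}
\|h\theta\|>N^{\kappa-1}\qquad(1\le h\le N^\kappa).
\end{equation}
In particular $N^\kappa<q^j<N^{K+1}$. We set
\[
w=\Big\lfloor\frac\kappa5\log_qN\Big\rfloor,\qquad Q=q^w,\qquad L=\Big\lceil\frac{6(K+1)}\kappa\Big\rceil,\qquad d=\nu(L+1),\qquad k=d-1.
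\]
With the exponent $c_d$ of $f_1$, we also set
\[
R=\big\lceil Q^{c_d/(2d)}\big\rceil,\qquad P=QR,\qquad U=\lfloor N/Q\rfloor.
\]
For large $N$ we have $R\le Q$, $Q^5\le N^\kappa$, $Q^L\ge N^{K+1}$ and $Q^{L+1}\le N^{2K+2}$.

\subsection{Step 1: Separating the blocks}

Choose $j_0\in[1,w]$ congruent to $j$ modulo $w$, and let $\cJ$ be as in Lemma~\ref{blocks}. Then $j\in\cJ\setminus\{j_0\}$, and every $j'\in\cJ$ lies in the range allowed in the theorem.

Each quotient $\lfloor(r_i+nm_i)/q^{j_0+Lw}\rfloor$ changes at most once for $0\le n<N$. We cut $I$ into at most $\nu+1$ intervals on which these quotients are constant, and apply Lemma~\ref{blocks} to each $f_i$. The sum becomes a sum of $O(1)$ expressions
\[
\Sigma=\sum_{n\in I'}G(n\theta+\beta)\prod_{s=1}^kG_s(n\theta_s+\beta_s).
\]
Here $I'\subset[0,N)$ is an interval, and $\theta_1,\dots,\theta_k$ are the numbers $m_i/q^{j'}$ with $j'\in\cJ$ and $(i,j')\ne(1,j)$. All the functions are $Q$-step functions, and
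\begin{equation}\label{Gsmall}
\|G\|_{U^d(\T)}^{2^d}\ll Q^{-c_d}.
\end{equation}
The summand of $\Sigma$ is defined for all $n\in\Z$.

\subsection{Step 2: Choosing the shifts}

For each $s$, let $\cB_s$ be the set given by Lemma~\ref{shifts} with $\theta'=\theta_s$. We claim that every arc $\mathcal A$ of length $1/P$ satisfies
\begin{equation}\label{spread}
|\{u\in\cB_s\,:\,u\theta\in\mathcal A\}|\ll\frac RP\,|\cB_s|.
\end{equation}
Write $\theta_s=m_i/q^{j'}$, and let $0<|h|<P$ and $|h'|<P$. Since $P\le N^\kappa$, our assumption leaves two possibilities.

The first is that $i=1$ and $h/q^j+h'/q^{j'}=0$. Then $|j-j'|\ge w$, so one of $h,h'$ is a multiple of $Q$ and determines the other. There are $O(R)$ such pairs.

The second is that $\|h\theta+h'\theta_s\|>N^{\kappa-1}$. These pairs contribute
\[
\ll P^2N^{1-\kappa}/U\ll Q^5N^{-\kappa}\le1
\]
to the double sum in Lemma~\ref{shifts}. This proves~\eqref{spread}.

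\subsection{Step 3: Removing all blocks but one}

Let $\mathbf u\in\cB_1\times\dots\times\cB_k$ and write $\sigma(\mathbf u)=u_1+\dots+u_k$. Replacing $n$ by $n+\sigma(\mathbf u)$ in the summand changes $\Sigma$ by $O(U)$. By Lemma~\ref{carry}, we may then delete $u_s$ from the argument of $G_s$ at a cost of $O(NQ/P+U)=O(N/R)$. Averaging over $\mathbf u$ gives
\[
\Sigma=\sum_{n\in I'}\E_{\mathbf u}\,G\big((n+\sigma(\mathbf u))\theta+\beta\big)\prod_{s=1}^kG_s\big((n+\sigma(\mathbf u)-u_s)\theta_s+\beta_s\big)+O(N/R).
\]
The factor with index $s$ no longer depends on $u_s$. We apply H\"older's inequality in $n$, then Lemma~\ref{box} for each $n$, and extend the sum to $0\le n<N$ by positivity. This gives
\[
\Big|\frac\Sigma N\Big|^{2^k}\ll\frac1R+\E_{\mathbf u,\mathbf u'}\ \frac1N\sum_{0\le n<N}\Delta_{\mathbf y}G\big((n+\sigma(\mathbf u))\theta+\beta\big),\qquad y_s=(u'_s-u_s)\theta.
\]
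The function $\Delta_{\mathbf y}G$ is bounded by $1$ and is constant on each of at most $2^kQ$ arcs which partition $\T$. By~\eqref{minor} and~\eqref{ET} with $M=Q^2$, we have $D_N(\theta)\ll Q^{-2}$. The average over $n$ can thus be replaced by an integral, with an error $O(1/Q)$. We obtain
\begin{equation}\label{afterbox}
\Big|\frac\Sigma N\Big|^{2^k}\ll\frac1R+\E_{\mathbf u,\mathbf u'}|\Phi(\mathbf y)|,\qquad\Phi(\mathbf y)=\int_\T\Delta_{\mathbf y}G(t)\,dt.
\end{equation}

\subsection{Step 4: The Gowers norm}

Divide $\T^k$ into $P^k$ cubes of side $1/P$. When $\mathbf u$ and $\mathbf u'$ are chosen uniformly at random, the coordinates $y_s$ are independent. By~\eqref{spread}, the point $\mathbf y$ lies in any given cube with probability $O((R/P)^k)$.

Since $\int_\T|G(t+\delta)-G(t)|\,dt\le2Q|\delta|$, the function $\Phi$ varies by $O(Q/P)=O(1/R)$ on each cube. Comparing $|\Phi(\mathbf y)|$ with its mean value on the cube containing $\mathbf y$, we find
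\[
\E_{\mathbf u,\mathbf u'}|\Phi(\mathbf y)|\ll\frac1R+R^k\int_{\T^k}|\Phi|.
\]
As $d=k+1$, we have $\int_{\T^k}|\Phi|^2=\|G\|_{U^d(\T)}^{2^d}$. By~\eqref{Gsmall}, the last term is $\ll R^{d-1}Q^{-c_d/2}\ll1/R$. Now~\eqref{afterbox} yields
\[
\Sigma\ll NR^{-1/2^k}\ll N^{1-\kappa c_d/(5d2^d)}.
\]
For $\eta=\kappa c_d/(6d2^d)$ and large $N$, this contradicts the hypothesis of the theorem. \qed

\section{Proof of Theorem~\ref{general}}\label{sec:general}

We set
\[
\rho=\Big\lceil\frac8\eps\Big\rceil,\qquad\kappa=\frac{\eps}{8(q+4)(K\rho+\rho+1)},\qquad H=N^\kappa,
\]
and take the value of $\eta$ given by Theorem~\ref{inverse} for $\nu=1$.

\subsection{Exceptional moduli are split}

Let $m\in\mathcal E$, and choose $j\ge0$ with $N^{3\kappa-1}\le m/q^j<qN^{3\kappa-1}$. For large $N$, the relation~\eqref{relation} at this $j$ satisfies the hypotheses of Lemma~\ref{top}. Hence $m$ is $(N^\kappa,N^{5\kappa-1})$-split, which proves (i).

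By~\eqref{splitsize}, it also follows that $\mathcal E$ is empty unless
\begin{equation}\label{Dlarge}
D\ge N^{1-6\kappa}/2.
\end{equation}
We assume~\eqref{Dlarge} from now on.

\subsection{Reading the digits from both ends}

Let $B=q^s$ with $s=\lfloor\rho^{-1}\log_qN\rfloor$, so that $B^\rho\le N\ll B^\rho$. Let $l$ be the least integer with $B^l>D$. Then $l\le K\rho+1$ for large $N$. We write each $m\in\mathcal E$ in base $B$:
\[
m=\sum_{i=0}^{l-1}a_iB^i,\qquad0\le a_i<B.
\]
For every $t$ in $T=\{1,\dots,l+\rho-1\}$, we apply Theorem~\ref{inverse} with $j=ts$. It gives a number $u_t=h_t+h'_tq^{k_t}\ne0$, where $k_t=j-j'$, such that
\begin{equation}\label{bohr}
\|u_tm/B^t\|\le HB^{-\rho}.
\end{equation}
Each triple $(h_t,h'_t,k_t)$ takes $O(H^2\log N)=O(H^3)$ values. We fix all these triples and count the corresponding $m$. Put
\[
T^-=\{t\in T\,:\,k_t\ge0\},\qquad T^+=\{t\in T\,:\,k_t<0\}.
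\]

\begin{lemma}\label{reading}
Let $0\le i<l$ and $i<t\le i+\rho$.
\begin{enumerate}
\item[(1)] If $t\in T^-$ and $a_0,\dots,a_{i-1}$ are given, then $a_i$ has $O(H^{q+1})$ possible values.
\item[(2)] If $t\in T^+$ and $a_{i+1},\dots,a_{l-1}$ are given, then $a_i$ has $O(H^3)$ possible values.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Here $u_t$ is an integer. By~\eqref{bohr}, $u_tm\equiv v\bmod B^t$ for an integer $v$ with $|v|\le HB^{t-\rho}\le HB^i$. Let $m'=a_0+\dots+a_{i-1}B^{i-1}$. Since $t\ge i+1$,
\[
u_tm'+u_ta_iB^i\equiv v\bmod B^{i+1}.
\]
This determines $v$ modulo $B^i$, leaving $O(H)$ values of $v$. Each of them determines $u_ta_i$ modulo $B$. By Lemma~\ref{binomial}(2), this leaves at most $(u_t,B)\le2H^q$ values of $a_i$.

(2) Here $1/(2H)\le|u_t|\le2H$, by Lemma~\ref{binomial}(1). The given digits confine $m$ to an interval of length $B^{i+1}\le B^t$. So $u_tm/B^t$ lies in an interval of length at most $2H$, and the integer nearest to it has $O(H)$ possible values. By~\eqref{bohr}, each value confines $m$ to an interval of length at most $4H^2B^{t-\rho}\le4H^2B^i$. Such an interval allows $O(H^2)$ values of $a_i$.
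\end{proof}

\subsection{The count}

Let $F^\pm$ be the set of $i\in\{0,\dots,l-1\}$ such that $\{i+1,\dots,i+\rho\}$ does not meet $T^\pm$. If we choose the digits from the lowest to the highest, Lemma~\ref{reading}(1) applies at every position outside $F^-$. If we choose them in the opposite order, Lemma~\ref{reading}(2) applies at every position outside $F^+$. The number of $m$ with the fixed triples is therefore
\[
\ll H^{(q+1)l}B^{\min(|F^-|,|F^+|)}.
\]
Suppose that both $F^-$ and $F^+$ are nonempty. We have $F^-+\{1,\dots,\rho\}\subset T^+$, so that $|T^+|\ge|F^-|+\rho-1$. In the same way $|T^-|\ge|F^+|+\rho-1$. Adding these inequalities gives
\[
|F^-|+|F^+|\le l-\rho+1.
\]
Since $B^{l-1}\le D$ and $B^\rho\gg N$, in all cases
\[
B^{\min(|F^-|,|F^+|)}\le1+B^{(l-\rho+1)/2}\ll1+B(D/N)^{1/2}.
\]
Summing over the triples and using~\eqref{Dlarge}, we conclude that
\[
|\mathcal E|\ll H^{(q+4)(l+\rho)}N^{1/\rho+3\kappa}(D/N)^{1/2}\ll N^{\eps/2}(D/N)^{1/2}.
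\]
This proves (ii) for large $N$. \qed

\section{Proof of Theorem~\ref{primes}}

Let $f$ be admissible and $0<\eps<1/3$. We show that, for some $\eta>0$,
\begin{equation}\label{Lambdasum}
\sum_{n\in\cP}\Lambda(n)f(n)\ll Ax^{-\eta}\qquad\text{if }\cP\subset(x/2,x]\text{ and }A:=|\cP|\ge x^{2/3+\eps}.
\end{equation}
This is enough. Indeed, take $f=t_\ell$, cut a general progression into dyadic pieces, and use partial summation. Subprogressions with at least $x^{2/3+\eps/2}$ terms are covered by~\eqref{Lambdasum} with $\eps/2$. The shorter ones, and the higher prime powers, are estimated trivially.

Let $m$ be the common difference of $\cP$, so that $m\le x/A\le x^{1/3-\eps}$. We may assume that the terms of $\cP$ are coprime to $m$, since otherwise the sum is $O(\log x)$. Put $F=f\mathbf 1_{\cP}$. We use Vaughan's identity~\cite[\S13.4]{IK} with both parameters equal to $x^{1/3}$. Up to factors $x^{o(1)}$, it reduces~\eqref{Lambdasum} to a power saving over $A$ in the sums
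\begin{align*}
S_{\mathrm I}&=\sum_{X<n\le2X}\ \max_{Y}\Big|\sum_{k\le Y}F(nk)\Big|&&(1/2\le X\le x^{1/3}),\\
S_{\mathrm{II}}&=\sum_{X<n\le2X}\ \sum_{k\ge1}\beta_n\alpha_kF(nk)&&(x^{1/3}\le X\le x^{2/3}),
\end{align*}
where $|\alpha_k|,|\beta_n|\le1$. Only the $n$ coprime to $m$ contribute.

\subsection{Sums of type I}

The multiples of $n$ in $\cP$ form a progression of difference $nm$ with at most $N=\lceil A/X\rceil$ terms. We have $mx^{2\eps}\le x^{1/3+\eps}\le N\le2x$ and $nm\le N^3$. We apply Theorem~\ref{general}(i) with $\eps/4$. The inner sum is at most $N^{1-\eta}$ unless $nm$ is $(H,\delta)$-split, where $H=N^{\eps/4}$ and $\delta=H/N$.

To count the split values, fix $h$ and $j$. By~\eqref{splitsize}, there are $O(H\log x)$ choices, and $\alpha=hm/q^j$ is at most $Hm\delta$. We need $|n\alpha-z|\le\delta$ for some integer $z\ge1$. This forces $z\le4X\alpha$, and each $z$ allows at most $1+2\delta/\alpha$ values of $n$. Hence the number of exceptional $n$ is
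\[
\ll XH^2m\delta\log x\ll Xx^{-\eps}.
\]
It follows that $S_{\mathrm I}\ll A(N^{-\eta}+x^{-\eps})$.

\subsection{Sums of type II}

We now put $N=\lfloor x^\eps\rfloor$. Then
\[
mN\le X,\qquad N\le A/X,\qquad xN/X\le A.
\]
Divide the integers of $(X,2X]$ coprime to $m$ into $O(X/N)$ progressions $\mathcal G$ of difference $m$, each with at most $N$ terms. For a given $\mathcal G$, consider the $k$ such that $nk\in\cP$ for some $n\in\mathcal G$. They lie in one class modulo $m$, and in an interval of length
\[
\ll mA/X+xmN/X^2\ll mA/X.
\]
We cover them by $O(A/(XN))$ disjoint progressions $\mathcal K$ in this class, each of difference $m$ and with at most $N$ terms. There are $O(A/N^2)$ pairs $(\mathcal G,\mathcal K)$ in all. By the Cauchy--Schwarz inequality,
\[
|S_{\mathrm{II}}|^2\ll\frac AN\sum_{(\mathcal G,\mathcal K)}\ \sum_{n,n'\in\mathcal G}\Big|\sum_{k\in\mathcal K}F(nk)\overline{F(n'k)}\Big|.
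\]
The conditions $nk,n'k\in\cP$ restrict $k\in\mathcal K$ to an interval. So the inner sum has the form considered in Theorem~\ref{inverse}, with $f_1=f$, $f_2=\bar f$, $m_1=nm$, $m_2=n'm$ and $K=\lceil2/\eps\rceil$. Let $\kappa$ be a small absolute constant, and let $\eta$ be the corresponding exponent. Call the pair $(n,n')$ \emph{bad} if one of its inner sums has modulus at least $N^{1-\eta}$. If there are $Z$ bad pairs, then
\begin{equation}\label{typeII}
|S_{\mathrm{II}}|^2\ll A^2\Big(N^{-\eta}+\frac Z{XN}\Big).
\end{equation}

Write $n'=n+vm$ with $|v|<N$. We apply Theorem~\ref{inverse} to every bad pair with the same $j$, chosen so that
\[
1/N\le m^2/q^j<q/N.
\]
We obtain $h,h',j'$ and $\iota\in\{0,1\}$ such that
\begin{equation}\label{badpair}
\Big\|n\gamma+\iota\,\frac{vh'm^2}{q^{j'}}\Big\|\le N^{\kappa-1},\qquad\gamma=\frac{hm}{q^j}+\frac{h'm}{q^{j'}},
\end{equation}
where $\gamma\ne0$ if $\iota=0$. There are $O(N^{2\kappa}\log x)$ choices of $(h,h',j',\iota)$. We show that each of them accounts for $O(XN^{1-3\kappa})$ pairs.

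\medskip\noindent
\underline{Case 1}: $\gamma=0$. Then $\iota=1$, and~\eqref{badpair} reads $\|v\alpha\|\le N^{\kappa-1}$ with $\alpha=hm^2/q^j\in[1/N,qN^{\kappa-1}]$. The integer nearest to $v\alpha$ has $O(N^\kappa)$ possible values, and each allows $O(N^\kappa)$ values of $v$. This gives $O(XN^{2\kappa})$ pairs, which is acceptable.

\medskip\noindent
\underline{Case 2}: $\gamma\ne0$. Fix $v$, and suppose that~\eqref{badpair} holds for at least $2XN^{-3\kappa}$ integers $n\le2X$. Put $\theta=m/q^j$, so that $1/(mN)\le\theta<q/(mN)$. By Lemma~\ref{vino}, there are an absolute constant $C$ and an integer $1\le g\le N^{C\kappa}$ such that
\[
\|g\gamma\|\le N^{C\kappa-1}/X\le N^{C\kappa-1}\theta.
\]
We fix $\kappa$ so small that $H=N^{(C+1)\kappa}\le N^{1/5}$. Lemma~\ref{top}, applied to $gh$ and $gh'$, shows that $m$ is $(H,2H\theta)$-split. Then~\eqref{splitsize} gives
\[
m\ge\frac1{4H^2\theta}>\frac{mN}{4qH^2},
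\]
which is false for large $N$. So each $v$ allows fewer than $2XN^{-3\kappa}$ values of $n$.

\medskip
Altogether $Z\ll XN^{1-\kappa}\log x$. By~\eqref{typeII}, this gives a power saving in $S_{\mathrm{II}}$ and completes the proof. \qed

\section{Proof of Theorem~\ref{single}}

Enlarging $\mathcal S$ can only decrease $m^*$, so we may assume that $\mathcal S$ contains the prime factors of $q$. Let $N=\lceil x/m\rceil$ and $K=\lceil1/\eps\rceil$. Then $x^\eps m^*\le N\le2x$, whence $m\le N^K$ and $m^*\ll N^{1-\eps}$.

Let $f$ be admissible, and let $\eta'$ be the exponent given by Theorem~\ref{general} for $\eps/4$ and $K$. Suppose that $x$ is large and that $S_f(N;m)\ge N^{1-\eta'}$. Then
\[
hm=zq^j+v,\qquad1\le h\le N^{\eps/4},\qquad z\ge1,\qquad0<|v|\le N^{\eps/4-1}q^j.
\]
The integers $X=hm$ and $Y=zq^j$ are distinct and at most $N^{K+2}$. They satisfy $X^*\le hm^*$ and $Y^*\le z$, so that
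\[
|X/Y-1|\;X^*\,Y^*\le N^{\eps/2-1}m^*\ll N^{-\eps/2}.
\]
By Lemma~\ref{ridout} with $\sigma=\eps/(4K+8)$, the left-hand side is $\gg_{\mathcal S}N^{-\eps/4}$. This is impossible once $x$ is large in terms of $\mathcal S$. Hence $S_f(N;m)\ll_{\mathcal S}x^{1-\eps\eta'}/m$, and the theorem follows from~\eqref{link}. \qed

\section{Proof of Theorem~\ref{main}}

\subsection{The upper bound}

Let $K=\lceil1/\eps\rceil$. Let $\eta'$ be an exponent for which Theorem~\ref{general} holds, with $\eps/2$ and $K$, for all the sequences $t_\ell$. We put $\eta=\eps\eta'/2$.

Consider the moduli $M/2<m\le M$, where $M=D/2^i\ge1$, and let $N=\lceil2x/M\rceil$. Then $x^\eps\le N\le3x/M$ and $M\le N^K$. If $S_{t_\ell}(N;m)<N^{1-\eta'}$ for every $\ell$, then~\eqref{link} gives, for large $x$,
\[
E(x;m)\le1+N^{1-\eta'}\le x^{1-\eta}/m.
\]
By Theorem~\ref{general}(ii), the number of remaining moduli in this range is at most
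\[
(b-1)N^{\eps/2}(M/N)^{1/2}\ll Mx^{-1/2+\eps/2}.
\]
The sum over $i\ge0$ is $O(Dx^{-1/2+\eps/2})$, which proves the upper bound for large $x$.

\subsection{The lower bound}

We use a classical identity. Let $k$ be the least integer with $q^k\ge2\sqrt x$, and put $m_0=q^k-1<2q\sqrt x$. For $1\le u\le q^k$,
\[
um_0=(u-1)q^k+\big(q^k-1-(u-1)\big).
\]
The two halves have complementary digits, so $s_q(um_0)=k(q-1)$. This applies to every multiple of $m_0$ in $[1,x+1)$.

Let $m$ be a multiple of $m_0$ and let $a\not\equiv k(q-1)\bmod b$. Then $A_{1,x+1}(a,b;0,m)=0$, and therefore $E(x;m)\ge x/(bm)>x^{1-\eta}/m$ for large $x$. There are $\lfloor D/m_0\rfloor$ such moduli up to $D$. \qed

\subsection{Proof of Corollary~\ref{sparse}}

We apply Theorem~\ref{main} with $\eps/4$. Since $D\le x^{1-\eps}$, the number of exceptional moduli is at most $Dx^{-1/2+\eps/4}\le\sqrt D\,x^{-\eps/4}$. Each of them satisfies $mE(x;m)\le2x$, and all the others satisfy $mE(x;m)\le x^{1-\eta}$. The corollary follows with the exponent $\min(\eta,\eps/4)$. \qed

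\end{document}
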